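\documentclass[12pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{cite}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathrm{i}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}

\title{Maxima of Dyson Brownian motion and Tracy--Widom concentration
for invariant functions of Gaussian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle \sloppy

\begin{abstract}
We prove that every conjugation invariant function of independent Gaussian
matrices which is Lipschitz for the operator norm is concentrated on the
Tracy--Widom scale, with constants independent of the number of matrices.
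This gives uniform bounds of optimal order for the maximum of Dyson's Brownian
motion over an arbitrary boundary, for the KPZ fixed point with arbitrary
initial data, and for the eigenvalues of polynomials in GUE matrices.
\end{abstract}

\section{Introduction and Results}\label{intro}

For $\beta\in\{1,2,4\}$, let $X=(X_1,\ldots,X_n)$, $X_1\leq\cdots\leq X_n$,
solve
\begin{equation}\label{DBM}
 dX_i=dB_i+\frac{\beta}{2}\sum_{j\neq i}\frac{dt}{X_i-X_j},
 \quad 1\leq i\leq n,
\end{equation}
with independent Brownian motions $B_i$. This is Dyson's Brownian motion
\cite{Dyson}. For $\beta=2$ it has two analogues on the half line
\cite{Grabiner,KT}. The system $X^{(C)}$ of type $C$ solves
\begin{equation}\label{wall}
 dX_i=dB_i+\frac{dt}{X_i}
 +\sum_{j\neq i}\Bigl(\frac{1}{X_i-X_j}+\frac{1}{X_i+X_j}\Bigr)dt,
\end{equation}
and in the system $X^{(D)}$ of type $D$ the terms $dt/X_i$ are dropped and the
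lowest particle is reflected at zero. All these processes will start from the
origin.

Borodin, Ferrari, Pr\"ahofer, Sasamoto and Warren \cite{BFPSW} showed that for
$\beta=2$
\begin{equation}\label{BFPSW}
 \sup_{0\leq s\leq t}X_n(s)\overset{d}{=}
 \begin{cases}
  X^{(C)}_m(t), & n=2m,\\
  X^{(D)}_m(t), & n=2m-1,
 \end{cases}
\end{equation}
where the systems on the right have $m$ particles. So the maximum of a largest
eigenvalue is again a largest eigenvalue, and it fluctuates on the
Tracy--Widom scale $\sqrt t\,n^{-1/6}$. Gaussian concentration only gives the
scale $\sqrt t$. Related identities were found in \cite{NR,FW}. They all
require $\beta=2$ and a special boundary.

In this paper we show that the bound $n^{-1/6}$ on the fluctuations needs no
exact formula. It is a consequence of rotational symmetry, and it holds for all
Lipschitz functionals of any number of Gaussian matrices.

Let $G=(G_1,\ldots,G_k)$ be real $n\times n$ matrices whose entries are
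independent standard Gaussian variables. A real function $\Phi$ of $G$ is
\emph{invariant} if $\Phi(OGO^T)=\Phi(G)$ for all orthogonal matrices $O$, where
$OGO^T=(OG_1O^T,\ldots,OG_kO^T)$. This setting includes conjugation invariant
functions of GOE, GUE and GSE matrices. For instance,
\begin{equation}\label{GUE}
 H_i=\tfrac12\bigl((1+\I)G_i+(1-\I)G_i^T\bigr),\quad 1\leq i\leq k,
\end{equation}
are independent GUE matrices. We write $\|\cdot\|$ for the operator norm,
$\|\cdot\|_p$ for the $\ell^p$ norm of the singular values, and $\nabla_i\Phi$
for the matrix of partial derivatives of $\Phi$ in the entries of $G_i$. The
letters $C,c$ denote positive absolute constants which may change from line to
line. In particular they depend neither on $n$ nor on $k$.

We say that an integrable random variable $Z$ is \emph{concentrated at scale
$\sigma$} if
\begin{equation}\label{def}
 \log\E e^{u(Z-\E Z)}\leq(\sigma u)^2+|\sigma u|^3\quad\text{for all }u\in\R.
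\end{equation}
Expanding at $u=0$, and using Markov's inequality with
$\sigma u=\pm\sqrt r/4$, one then has
\begin{equation}\label{tails}
 \Var Z\leq2\sigma^2,\qquad
 \mathbb{P}(|Z-\E Z|\geq r\sigma)\leq2e^{-r^{3/2}/6},\quad r\geq0.
\end{equation}

The main result is the following.

\begin{thm}\label{main}
Let $\Phi$ be invariant.

{\rm (a)} If $\Phi$ and its gradient are square integrable, then
\begin{equation}\label{poincare}
 \Var\Phi(G)\leq Cn^{-1/3}\sum_{i=1}^k\E\|\nabla_i\Phi(G)\|_{3/2}^2 .
\end{equation}

{\rm (b)} If for all $G,G'$
\begin{equation}\label{lip}
 |\Phi(G)-\Phi(G')|\leq\Bigl(\sum_{i=1}^k\|G_i-G_i'\|^2\Bigr)^{1/2},
\end{equation}
then $\Phi(G)$ is concentrated at scale $Cn^{-1/6}$.
\end{thm}

All the exponents are optimal. The largest eigenvalue of $(G_1+G_1^T)/2$ shows
this for the powers of $n$ and for the power $r^{3/2}$ in (\ref{tails}), see
\cite{TW,LR}. The function $\Tr G_1$ shows that the index $3/2$ in
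(\ref{poincare}) cannot be increased. Without invariance both statements fail,
already for a single matrix entry. Note that the theorem concerns fluctuations
around the mean. It does not locate the mean or identify a limit law.

For the particle systems we obtain

\begin{thm}\label{paths}
Let $X$ be the process (\ref{DBM}) with $\beta=1,2$ or $4$, or the system of
type $C$ or $D$ with $n$ particles. Let $F$ be a real functional on
$C([0,t];\R^n)$ with
$|F(x)-F(x')|\leq\max_j\sup_{s\leq t}|x_j(s)-x_j'(s)|$. Then $F(X)$ is
concentrated at scale $C\sqrt t\,n^{-1/6}$. In particular this holds for
\begin{equation}
 \sup_{0\leq s\leq t}\bigl(X_n(s)-f(s)\bigr),
\end{equation}
with the same constant for every boundary $f:[0,t]\to(-\infty,\infty]$ which is
bounded below and not identically infinite.
\end{thm}

Since no logarithm is lost, the bounds survive the limit $n\to\infty$. Let
$\A_1>\A_2>\cdots$ be the stationary Airy line ensemble \cite{CH} and let
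$\mathfrak h(t,x)$ be the KPZ fixed point \cite{MQR}.

\begin{cor}\label{airy}
Any function of finitely many values $\A_j(x)$ which is $1$-Lipschitz for the
maximum norm is concentrated at scale $C$. For every deterministic initial
condition for which $\mathfrak h(t,x)$ is almost surely finite,
$\mathfrak h(t,x)$ is concentrated at scale $Ct^{1/3}$.
\end{cor}

Theorem \ref{main} also applies to models for which no exact formulas are
available. Here are two examples.

\begin{cor}\label{poly}
Let $\hat H_i=n^{-1/2}H_i$, $1\leq i\leq k$, be independent normalized GUE
matrices. For Hermitian matrices $A_0,\ldots,A_k$ of any size, each ordered
eigenvalue of $A_0\otimes I+\sum_{i=1}^kA_i\otimes\hat H_i$ is concentrated at
scale $C\|\sum_{i=1}^kA_i^2\|^{1/2}n^{-2/3}$. For every self-adjoint
noncommutative polynomial $p$, each ordered eigenvalue of
$p(\hat H_1,\ldots,\hat H_k)$ has variance at most $C_p\,n^{-4/3}$, where $C_p$
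depends only on $p$.
\end{cor}

\begin{cor}\label{glass}
Let $\xi(q)=\sum_{p=1}^Pa_p^2q^{2p}$ and let $\mathcal H$ be the centred
Gaussian field on the unit sphere of $\R^n$ with covariance
$n\,\xi(\langle v,v'\rangle)$, that is, the Hamiltonian of an even mixed
spherical spin glass. Then $\max_v\mathcal H(v)$, and
$T\log\int e^{\mathcal H(v)/T}dv$ for every $T>0$, have variance at most
$C\xi'(1)\,n^{2/3}$.
\end{cor}

Fluctuations smaller than Gaussian concentration predicts are known as
superconcentration \cite{Chatterjee}. The general method for proving it,
hypercontractivity, typically gains a logarithm. Bounds of the correct order
have come from the analysis of particular models: from tridiagonal matrices
\cite{LR}, from rigidity of eigenvalues \cite{EYY}, or from Sobolev inequalities
for the eigenvalues of a single matrix \cite{BEY}. Rigidity and a union bound
over times give the scale in Theorem \ref{paths} up to logarithmic factors,
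which is not enough for Corollary \ref{airy}. Tail bounds for KPZ models with
general initial data, such as those of \cite{CG}, have constants that depend on
assumptions about the data. For the norm of a general polynomial in GUE
matrices the deviation bounds of \cite{CGVH} work at scale $n^{-1/2}$, up to a
logarithm, while the scale $n^{-2/3+\varepsilon}$ was reached for quadratic
polynomials in \cite{FKN}. Unlike Corollary \ref{poly}, those results also
locate the norm. For the ground state energy in Corollary \ref{glass}, the bound
$o(n)$ was proved in \cite{CS}. We know of no earlier bound that gains a power
of $n$ for the whole class in Theorem \ref{main}.

The proof is based on matrix valued functions. A function $M$ of $G$ with values
in the real $n\times n$ matrices is \emph{equivariant} if
$M(OGO^T)=OM(G)O^T$ for all orthogonal $O$. The gradients $\nabla_i\Phi$ of an
invariant function have this property. We write $|M|=\|M\|_2$, and
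$|\nabla M|^2$ for the sum of the squares of all first derivatives of all
entries of $M$. Let
\begin{equation}
 P_tM(G)=\E\bigl[M(G^{(t)})\,\big|\,G\bigr],\qquad
 G^{(t)}=e^{-t}G+\sqrt{1-e^{-2t}}\,G',
\end{equation}
be the Ornstein--Uhlenbeck semigroup, where $G'$ is an independent copy of $G$.
A function is \emph{regular} if it is smooth and it and each of its derivatives
grow at most exponentially. For $\theta\geq0$, a \emph{$\theta$-weight} is a
positive, regular, invariant function $g$ with $|\nabla g|\leq\theta g$.

The key estimate says that a small amount of noise forces an equivariant matrix
to have many singular values of comparable size.

\begin{prop}\label{smooth}
Let $g$ be a $\theta$-weight and let $32(\theta n^{-1/2}+n^{-1})\leq t\leq1$.
Then for every regular equivariant $M$,
\begin{equation}\label{smoothe}
 \E\bigl[g\,\|P_tM\|_4^2\bigr]\leq\frac{C}{\sqrt{nt^3}}\,
 \E\bigl[(P_tg)\,|M|^2\bigr].
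\end{equation}
\end{prop}
\noindent
This is proved in Section \ref{secsmooth}. The idea is as follows. An
equivariant polynomial is a combination of words in the $G_i$ and $G_i^T$ with
invariant coefficients. For large $n$, a matrix divergence $\D$ acts on
Wick ordered words by deleting the first letter, and it is an isometry away
from the empty word. These are the Cuntz relations of large $n$ matrix
mechanics \cite{GG,HS}. Equivariance gives an exact version of this isometry at
finite $n$, with an error that does not depend on $k$. We use it to remove the
letters of the first factor of $MM^T$ one by one. Gaussian annihilation
operators were recently used in a different way in \cite{BKNPW}, to compare
expected norms with their free limits.

From the case $g=1$ we deduce

\begin{prop}\label{sobolev}
Let $M$ be equivariant. Whenever the right hand sides are finite,
\begin{align}
 \E\|M\|_3^2&\leq Cn^{-1/3}\,\E\bigl(|M|^2+|\nabla M|^2\bigr),\label{sob}\\
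 \E|P_tM|^2&\leq\frac{C}{nt^3}\,\E\|M\|_1^2,\qquad0<t\leq1.\label{ultra}
\end{align}
If the entries of $M$ are polynomials of degree at most $d$, then
\begin{equation}\label{haag}
 \E\|M\|^2\leq C\,\frac{(d+1)^3}{n}\,\E|M|^2.
\end{equation}
\end{prop}
\noindent
The proof is in Section \ref{secsob}. The bounds (\ref{haag}) and (\ref{ultra})
are finite $n$ forms of Haagerup's inequality \cite{Haagerup} and of the
ultracontractivity of the free Ornstein--Uhlenbeck semigroup
\cite{Biane,Bozejko}. If $v(G)$ is a unit vector such that $vv^T$ is
equivariant, then (\ref{ultra}) gives
\begin{equation}
 \E\langle v(G),v(G^{(t)})\rangle^2=\E|P_{t/2}(vv^T)|^2\leq\frac{C}{nt^3},
 \qquad0<t\leq1.
\end{equation}
So no equivariant choice of a direction withstands noise $t\gg n^{-1/3}$. This
is the threshold found in \cite{BLZ} for the top eigenvector of a Wigner
matrix, with $t$ the fraction of resampled entries.

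Theorem \ref{main} is derived from the two propositions in Section
\ref{secmain}. Theorem \ref{paths} and the corollaries are proved in Section
\ref{secappl}.

\section{Proof of Proposition \ref{smooth}}\label{secsmooth}

We work with finite families $Y=(Y_\iota)$ of regular equivariant functions.
Traces, transposes and multiplication by a matrix act on each member. The
quantities $|Y|^2$, $|\nabla Y|^2$, $|\Tr Y|^2$ and the Hilbert--Schmidt product
$\langle Y,Y'\rangle$ are summed over $\iota$. Regularity justifies all
integrations by parts below.

Put $G^a=G_a$ and $G^{k+a}=G_a^T$ for $1\leq a\leq k$. For $1\leq a\leq2k$ let
$\partial^a_{pc}$ be the derivative in the entry $G^a_{pc}$. Each variable is
listed twice, so $\sum_{a,p,c}|\partial^a_{pc}Y|^2=2|\nabla Y|^2$. Define
\begin{equation}
 (\D_aY_\iota)_{cb}=\frac1{\sqrt n}\sum_{p=1}^n\partial^a_{pc}(Y_\iota)_{pb},
 \qquad \D Y=(\D_aY_\iota)_{a,\iota}.
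\end{equation}
This is the matrix product of $n^{-1/2}(\partial^a)^T$ with $Y_\iota$. Under
orthogonal conjugation $\partial^a$ transforms like $G^a$, so $\D Y$ is again an
equivariant family. So is $P_hY$, and $\D P_h=e^{-h}P_h\D$.

If $R$ is a single matrix valued function, then
\[
 \bigl(\D_a(Y_\iota R)-(\D_aY_\iota)R\bigr)_{cd}
 =\frac1{\sqrt n}\sum_{p,b}(Y_\iota)_{pb}\,\partial^a_{pc}R_{bd}.
\]
The Cauchy--Schwarz inequality in $(p,b)$ gives the first of the bounds
\begin{equation}\label{leib}
 |\D(YR)-(\D Y)R|^2\leq\frac2n|Y|^2|\nabla R|^2,\qquad
 |\D(fY)-f\D Y|^2\leq\frac2n|Y|^2|\nabla f|^2.
\end{equation}
The second, for a scalar function $f$, follows in the same way.

Symmetry enters the proof only through the next lemma.

\begin{lem}\label{ward}
For every regular equivariant family $Y$,
\begin{equation}\label{warde}
 \Bigl|\,\E|\D Y|^2+\frac1n\E|\Tr Y|^2-\E|Y|^2\Bigr|
 \leq\frac2n\,\E\bigl(|Y|^2+|\nabla Y|^2\bigr).
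\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{ward}]
It suffices to treat a single matrix $Y$. Let $A=E_{pq}-E_{qp}$, where the
$E_{pq}$ are the matrix units. Differentiating
$Y(e^{sA}Ge^{-sA})=e^{sA}Y(G)e^{-sA}$ at $s=0$ gives
\[
 \sum_{a,c}\bigl(G^a_{qc}\partial^a_{pc}-G^a_{pc}\partial^a_{qc}\bigr)Y=AY-YA.
\]
Here the terms with $a\leq k$ come from $AG_i$, and those with $a>k$ from
$-G_iA$. The $(p,b)$ entry of the right hand side is
$Y_{qb}-\delta_{pq}Y_{pb}-\delta_{qb}Y_{pp}+\delta_{pb}Y_{pq}$. Summing these
entries over $p$ we obtain
\begin{equation}
 \sum_{a,c,p}\bigl(G^a_{qc}\partial^a_{pc}Y_{pb}
 -G^a_{pc}\partial^a_{qc}Y_{pb}\bigr)=(n-1)Y_{qb}-\delta_{qb}\Tr Y+Y_{bq}.
\end{equation}
Multiply by $Y_{qb}$, sum over $q,b$ and take expectations. After Gaussian
integration by parts on the left, the second derivatives cancel and there
remains
\[
 \sum_{a,c,p,q,b}\E\bigl[\partial^a_{pc}Y_{pb}\,\partial^a_{qc}Y_{qb}\bigr]-J
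 =n\,\E|\D Y|^2-J,\qquad
 J=\sum_{a,c,p,q,b}\E\bigl[\partial^a_{qc}Y_{pb}\,\partial^a_{pc}Y_{qb}\bigr].
\]
Therefore
\begin{equation}
 n\,\E|\D Y|^2+\E|\Tr Y|^2-n\,\E|Y|^2=\E\langle Y,Y^T\rangle-\E|Y|^2+J.
\end{equation}
By Cauchy--Schwarz, $|\langle Y,Y^T\rangle|\leq|Y|^2$ and
$|J|\leq2\E|\nabla Y|^2$.
\end{proof}

From now on $\theta$ and $t$ are as in the proposition. We write
\[
 [Y]_g^2=\E[g|Y|^2],\qquad\mu=\theta n^{-1/2},\qquad\delta=4(\mu+n^{-1}),
\]
and use the same bracket for $\nabla Y$ and $\Tr Y$. By assumption $\mu\leq1$,
$\delta\leq t/8$ and $nt\geq32$.

\begin{lem}\label{weighted}
For every $\theta$-weight $g$ and every regular equivariant family $Y$,
\begin{align}
 [\D Y]_g^2&\leq(1+\delta)[Y]_g^2+\frac8n[\nabla Y]_g^2,\label{up}\\
 (1-\delta)[Y]_g^2&\leq[\D Y]_g^2+\frac1n[\Tr Y]_g^2+\frac4n[\nabla Y]_g^2.
 \label{low}
\end{align}
\end{lem}

\begin{proof}[Proof of Lemma \ref{weighted}]
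Since $\log g$ is Lipschitz, $f=\sqrt g$ is regular. It is invariant and
$|\nabla f|\leq\theta f/2$. Apply Lemma \ref{ward} to $fY$. With
$x^2=\E|\D(fY)|^2$ this gives
\begin{equation}\label{w1}
 \Bigl|x^2+\frac1n[\Tr Y]_g^2-[Y]_g^2\Bigr|
 \leq\Bigl(\frac2n+\mu^2\Bigr)[Y]_g^2+\frac4n[\nabla Y]_g^2.
\end{equation}
By (\ref{leib}), the numbers $x\geq0$ and $[\D Y]_g$ differ by at most
$\mu[Y]_g/\sqrt2$. Hence
\begin{equation}\label{w2}
 [\D Y]_g^2\leq(1+\mu)x^2+\mu[Y]_g^2,\qquad
 x^2\leq(1+\mu)[\D Y]_g^2+\mu[Y]_g^2.
\end{equation}
The first inequality and (\ref{w1}) give (\ref{up}). The second and (\ref{w1})
give
\[
 (1-2\mu-2/n)[Y]_g^2\leq(1+\mu)[\D Y]_g^2+\frac1n[\Tr Y]_g^2
 +\frac4n[\nabla Y]_g^2,
\]
and (\ref{low}) follows on dividing by $1+\mu$.
\end{proof}

Next we show that the iterated divergences of $P_tM$ decay geometrically.

\begin{lem}\label{decay}
Let $M_j=\D^jP_tM$. For $0\leq j\leq nt/8$,
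\begin{equation}\label{decaye}
 [M_j]_g^2+t\,[\nabla M_j]_g^2\leq e^{-7jt/8}\,[M]_{P_tg}^2.
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{decay}]
For a scalar function $\varphi$ one has
$\nabla P_h\varphi=(e^{2h}-1)^{-1/2}\,\E[G'\varphi(G^{(h)})\,|\,G]$. Bessel's
inequality then gives
$(P_h\varphi)^2+2h|\nabla P_h\varphi|^2\leq P_h(\varphi^2)$. We sum this over
the entries of a family $Y$ and integrate against $g$. Since $P_h$ is symmetric,
\begin{equation}\label{rev}
 [P_hY]_g^2+2h\,[\nabla P_hY]_g^2\leq[Y]_{P_hg}^2.
\end{equation}
This proves the case $j=0$. Together with (\ref{up}) it also gives
\begin{equation}\label{step}
 [\D P_hY]_g^2\leq(1+\delta)[Y]_{P_hg}^2\qquad\text{if }h\geq4/n.
\end{equation}
Each $P_hg$ is again a $\theta$-weight, because
$|\nabla P_hg|\leq P_h|\nabla g|\leq\theta P_hg$. So (\ref{step}) can be
iterated. For $j\geq1$ take $h=t/(2j)\geq4/n$. From $\D P_h=e^{-h}P_h\D$ we get
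\[
 M_j=e^{-jt/2}\,e^{-hj(j-1)/2}\,P_{t/2}(\D P_h)^jM.
\]
Use (\ref{rev}) once, with time $t/2$, and then (\ref{step}) $j$ times. The left
hand side of (\ref{decaye}) is then at most $e^{-jt}(1+\delta)^j[M]_{P_tg}^2$,
and $\delta\leq t/8$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
By homogeneity we may assume $\E g=1$ and $[M]_{P_tg}=1$. Let
$L=\lfloor nt/8\rfloor\geq nt/16$, and define $w\geq1$ and $R$ by
\begin{equation}\label{defw}
 w^2=1+|M_0|^2+t\sum_{j=0}^Le^{jt/2}|M_j|^2,\qquad R=\frac{M_0^T}{w}.
\end{equation}
The function $w$ is invariant, $R$ is regular and equivariant, and $|R|\leq1$.
As $w$ is the Euclidean norm of a vector,
$|\nabla w|^2\leq|\nabla M_0|^2+t\sum_{j\leq L}e^{jt/2}|\nabla M_j|^2$. Since
$t\sum_{j\geq0}e^{-3jt/8}\leq C$, Lemma \ref{decay} gives
\begin{equation}\label{wb}
 \E[gw^2]\leq C,\qquad\E[g|\nabla w|^2]\leq C/t.
\end{equation}
Put $r_j=\E[g|M_j|^2|\nabla R|^2]$. From (\ref{defw}) and
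$w|\nabla R|\leq|\nabla M_0|+|\nabla w|$ we obtain
\begin{equation}\label{rb}
 \sum_{j=0}^Le^{jt/2}r_j\leq\frac1t\,\E\bigl[gw^2|\nabla R|^2\bigr]
 \leq\frac{C}{t^2}.
\end{equation}

Now consider the equivariant families $Y_j=M_jR$, and let $y_j=[Y_j]_g^2$. Since
$|R|\leq1$,
\[
 |Y_j|\leq|M_j|,\qquad|\Tr Y_j|\leq|M_j|,\qquad
 |\nabla Y_j|\leq|\nabla M_j|+|M_j||\nabla R|.
\]
By (\ref{leib}), $[\D Y_j-Y_{j+1}]_g^2\leq2r_j/n$. Inserting these bounds in
(\ref{low}), we find for $0\leq j<L$
\[
 \Bigl(1-\frac t8\Bigr)y_j\leq\Bigl(1+\frac t8\Bigr)y_{j+1}
 +\Bigl(1+\frac8t\Bigr)\frac{2r_j}{n}+\frac1n[M_j]_g^2
 +\frac8n\bigl([\nabla M_j]_g^2+r_j\bigr).
\]
We have $(1+t/8)/(1-t/8)\leq e^{t/2}$, so by Lemma \ref{decay}
\begin{equation}
 y_j\leq e^{t/2}y_{j+1}+\frac{C}{nt}\bigl(r_j+e^{-7jt/8}\bigr).
\end{equation}
Multiply by $e^{jt/2}$ and sum over $j<L$. Using (\ref{rb}) and
$y_L\leq[M_L]_g^2\leq e^{-7Lt/8}$, we get
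\begin{equation}
 y_0\leq e^{-3Lt/8}+\frac{C}{nt}\Bigl(\frac1{t^2}+\frac1t\Bigr)
 \leq\frac{C}{nt^3}.
\end{equation}
In the last step we used $e^{-3Lt/8}\leq C/(Lt)\leq C/(nt^2)$.

Finally, $|M_0M_0^T|^2=\|M_0\|_4^4$, so $y_0=\E[g\|M_0\|_4^4/w^2]$. By
Cauchy--Schwarz and (\ref{wb}),
\[
 \E\bigl[g\|M_0\|_4^2\bigr]\leq\bigl(y_0\,\E[gw^2]\bigr)^{1/2}
 \leq C(nt^3)^{-1/2}.
\]
As $M_0=P_tM$, this is (\ref{smoothe}).
\end{proof}

\section{Proof of Proposition \ref{sobolev}}\label{secsob}

Let $\Pi_d$ be the projection on the Hermite polynomials of total degree $d$,
applied entrywise. It commutes with orthogonal changes of variables, so it
preserves equivariance. Recall that $P_t\Pi_d=e^{-dt}\Pi_d$ and
\begin{equation}\label{H1}
 \E\bigl(|M|^2+|\nabla M|^2\bigr)=\sum_{d\geq0}(d+1)\,\E|\Pi_dM|^2.
\end{equation}

We first prove (\ref{sob}). By truncating the Hermite expansion we may assume
that $M$ is a polynomial. Write $M=\sum_{l\geq0}N_l$, where
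\[
 N_l=\sum_{2^l\leq d+1<2^{l+1}}\Pi_dM,\qquad m_l=(\E|N_l|^2)^{1/2}.
\]
For $t=2^{-l}$ we have $N_l=P_tN_l'$ with an equivariant polynomial $N_l'$ such
that $\E|N_l'|^2\leq e^4m_l^2$. If $nt\geq32$, Proposition \ref{smooth} with
$g=1$ and $\theta=0$ gives
\begin{equation}\label{b4}
 \bigl(\E\|N_l\|_4^2\bigr)^{1/2}\leq C(2^{3l}/n)^{1/4}m_l.
\end{equation}
If $nt<32$ the same bound holds because $\|N_l\|_4\leq|N_l|$. From
$\|N\|_{12/5}\leq|N|^{2/3}\|N\|_4^{1/3}$ and H\"older's inequality we also get
\begin{equation}
 \bigl(\E\|N_l\|_{12/5}^2\bigr)^{1/2}\leq C(2^{3l}/n)^{1/12}m_l.
\end{equation}
Since $\frac14+\frac5{12}=\frac23$, H\"older's inequality for matrices gives
\[
 \|M\|_3^2=\|M^TM\|_{3/2}\leq2\sum_{l\leq l'}\|N_l\|_4\|N_{l'}\|_{12/5}.
\]
Taking expectations,
\[
 \E\|M\|_3^2\leq Cn^{-1/3}\sum_{l\leq l'}2^{-(l'-l)/4}
 \bigl(2^{l/2}m_l\bigr)\bigl(2^{l'/2}m_{l'}\bigr)
 \leq Cn^{-1/3}\sum_l2^lm_l^2.
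\]
In view of (\ref{H1}) this proves (\ref{sob}).

For (\ref{ultra}) we use Nash's argument, see \cite{BGL}. Let
$K=\E\|M\|_1^2>0$ and $y(t)=\E|P_tM|^2$. Then $\E\|P_tM\|_1^2\leq K$ by Jensen's
inequality, and $y'=-2\E|\nabla P_tM|^2$. The inequality
$|N|\leq\|N\|_1^{1/4}\|N\|_3^{3/4}$ and (\ref{sob}) give
\[
 y^{4/3}\leq K^{1/3}\,\E\|P_tM\|_3^2\leq C(K/n)^{1/3}(y-y'/2).
\]
Hence $z=e^{-2t}y$ satisfies $-z'\geq c(n/K)^{1/3}z^{4/3}$. Integrating, we
obtain $z(t)\leq CK/(nt^3)$, which gives (\ref{ultra}).

The bound (\ref{haag}) follows by duality. Let $Q$ be the projection on the top
eigenspace of $M^TM$ and let $\psi=MQ/\Tr Q$. Then $\psi$ is equivariant,
$\|\psi\|_1=\|M\|$ and $\langle\psi,M\rangle=\|M\|^2$. With $t=1/(d+1)$, write
$M=P_tM'$, where $\E|M'|^2\leq e^2\E|M|^2$. By (\ref{ultra}),
\[
 \E\|M\|^2=\E\langle P_t\psi,M'\rangle
 \leq C(nt^3)^{-1/2}\bigl(\E\|M\|^2\bigr)^{1/2}\bigl(\E|M|^2\bigr)^{1/2},
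\]
and (\ref{haag}) follows. \qed

\section{Proof of Theorem \ref{main}}\label{secmain}

Throughout this section $\psi_i=\nabla_i\Phi$. These functions are equivariant.

\begin{proof}[Proof of part (a)]
Let $U_i=\sum_{d\geq0}(d+1)^{-1}\Pi_d\psi_i$ and
$v_i=\E\langle\psi_i,U_i\rangle$. The Hermite expansion of $\Phi$ gives
$\Var\Phi=\sum_iv_i$, and (\ref{H1}) gives $v_i=\E(|U_i|^2+|\nabla U_i|^2)$. By
H\"older's inequality and (\ref{sob}),
\[
 v_i^2\leq\E\|\psi_i\|_{3/2}^2\;\E\|U_i\|_3^2
 \leq Cn^{-1/3}\,v_i\,\E\|\psi_i\|_{3/2}^2.
\]
So $v_i\leq Cn^{-1/3}\E\|\psi_i\|_{3/2}^2$, and we sum over $i$.
\end{proof}

The following lemma will be used for all approximations.

\begin{lem}\label{closed}
If $Z_1,Z_2,\ldots$ are concentrated at scale $\sigma$ and converge in law to a
real random variable $Z$, then $Z$ is concentrated at scale $\sigma$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{closed}]
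Both $(Z_j)$ and $(Z_j-\E Z_j)$ are tight, so the means $\E Z_j$ are bounded. By
(\ref{def}), $\sup_j\E e^{uZ_j}<\infty$ for every real $u$. Uniform
integrability then gives $\E Z_j\to\E Z$ and $\E e^{uZ_j}\to\E e^{uZ}$.
\end{proof}

\begin{proof}[Proof of part (b)]
The functions $P_\varepsilon\Phi$ are invariant, satisfy (\ref{lip}), and tend
to $\Phi$ as $\varepsilon\to0$. By Lemma \ref{closed} we may therefore assume
that $\Phi$ is smooth, with bounded derivatives of every positive order. The
trace norm is dual to the operator norm, so (\ref{lip}) gives
$\sum_i\|\psi_i\|_1^2\leq1$. By convexity,
\begin{equation}\label{one}
 \sum_i\|P_h\psi_i\|_1^2\leq1\quad\text{everywhere, for all }h\geq0.
\end{equation}

For $\theta>0$ let $\Lambda(\theta)=\log\E e^{\theta(\Phi-\E\Phi)}$ and
$g=e^{\theta\Phi}/\E e^{\theta\Phi}$. Then $g$ is a $\theta$-weight with
$\E g=1$. As in \cite{BGH}, we start from the Gaussian covariance identity:
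\begin{equation}\label{cov}
 \Lambda'(\theta)=\operatorname{Cov}(g,\Phi)
 =\theta\int_0^\infty e^{-t}\sum_i\E\bigl[g\langle\psi_i,P_t\psi_i\rangle\bigr]dt
 \leq\theta\int_0^\infty e^{-t}\sqrt{S(t)}\,dt,
\end{equation}
where $S(t)=\sum_i\E[g\|P_t\psi_i\|_4^2]$. Here we used
$\langle\psi,N\rangle\leq\|\psi\|_1\|N\|_4$, Cauchy--Schwarz and (\ref{one}).
Also $S(t)\leq1$, by (\ref{one}).

Let $\tau=64(\theta n^{-1/2}+n^{-1/3})$. We claim that the last integral in
(\ref{cov}) is at most $C\tau$. This is clear if $\tau>1$, so let $\tau\leq1$.
For $t\geq\tau$ put
\[
 s=\min(t/2,1),\qquad\kappa=(ns^3)^{-1/2},\qquad\varphi_i=P_{t-2s}\psi_i.
\]
Proposition \ref{smooth} applies at time $s$ with either of the weights $g$ and
$P_sg$. It gives
\begin{align}
 S(t)&\leq C\kappa\sum_i\E\bigl[(P_sg)|P_s\varphi_i|^2\bigr],\label{s1}\\
 \sum_i\E\bigl[(P_sg)\|P_s\varphi_i\|_4^2\bigr]
 &\leq C\kappa\sum_i\E\bigl[(P_{2s}g)|\varphi_i|^2\bigr]\leq C\kappa.\label{s2}
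\end{align}
Now use $|N|^2\leq(\|N\|_1^2)^{1/3}(\|N\|_4^2)^{2/3}$. By H\"older's inequality,
(\ref{one}) and (\ref{s2}), the sum in (\ref{s1}) is at most $C\kappa^{2/3}$.
Thus $\sqrt{S(t)}\leq C\kappa^{5/6}=C(ns^3)^{-5/12}$. Since $\tau\geq n^{-1/3}$,
\[
 \int_0^\infty e^{-t}\sqrt{S(t)}\,dt\leq\tau+Cn^{-5/12}\tau^{-1/4}
 \leq\tau+Cn^{-1/3}\leq C\tau,
\]
as claimed. Integrating (\ref{cov}) in $\theta$ we obtain
\begin{equation}
 \Lambda(\theta)\leq C\bigl((\theta n^{-1/6})^2+(\theta n^{-1/6})^3\bigr).
\end{equation}
The same argument applies to $-\Phi$, which completes the proof.
\end{proof}

\section{Proofs of Theorem \ref{paths} and the corollaries}\label{secappl}

\begin{proof}[Proof of Theorem \ref{paths}]
Let $W_1,W_2,W_3$ be real $N\times N$ matrices of independent standard Brownian
motions, and put $W_a^\pm=(W_a\pm W_a^T)/2$. Let $q_1,q_2,q_3$ be the imaginary
quaternion units, written as complex $2\times2$ matrices. For $N=n$ and
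$\beta=1,2,4$, the process $X$ is the eigenvalue process of
\[
 W_1^+,\qquad W_1^++\I W_1^-,\qquad
 W_1^+\otimes I_2+\sum_{a=1}^3W_a^-\otimes q_a,
\]
respectively \cite{Dyson}. In the last case each double eigenvalue is counted
once. The systems of type $C$ and $D$ are formed by the $n$ largest eigenvalues
of $\sqrt2\,\I W_1^-$ with $N=2n+1$ and $N=2n$, respectively
\cite{Grabiner,KT}.

Replace each $W_a$ by its linear interpolation at the times $jt/K$,
$0\leq j\leq K$, and call the resulting eigenvalue process $X^K$. The
interpolation has the form $\sum_{j=1}^Kc_j(s)G_{a,j}$, with independent
standard Gaussian matrices $G_{a,j}$ and $\sum_jc_j(s)^2\leq t$. Ordered
eigenvalues are $1$-Lipschitz for the operator norm. So by Cauchy--Schwarz,
$F(X^K)/(C\sqrt t)$ satisfies (\ref{lip}) as a function of the $3K$ matrices
$G_{a,j}$. It is also invariant. By Theorem \ref{main}(b), $F(X^K)$ is
concentrated at scale $C\sqrt t\,n^{-1/6}$, uniformly in $K$. As $K\to\infty$,
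$X^K\to X$ uniformly on $[0,t]$, and Lemma \ref{closed} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{airy}]
Take $\beta=2$. With $u=n^{-1/3}x$, the variables
\[
 n^{1/6}\bigl(e^{-u}X_{n+1-j}(e^{2u})-2\sqrt n\bigr)
\]
converge to $\A_j(x)$ in the sense of finite dimensional distributions
\cite{CH,DOV}. For finitely many values of $u$, the matrices $e^{-u}W_1(e^{2u})$
can be written as $\sum_ic_i(u)G_i$ with $\sum_ic_i(u)^2=1$. The first statement
now follows from Theorem \ref{main}(b) and Lemma \ref{closed}, as above.

For the second we use the variational formula \cite{MQR}: for fixed $t,x$ and
initial condition $\mathfrak h_0$,
\[
 \mathfrak h(t,x)\overset{d}{=}t^{1/3}\sup_{y\in\R}\bigl(\A_1(y)+f(y)\bigr),
 \qquad f(y)=t^{-1/3}\mathfrak h_0(x+t^{2/3}y)-y^2.
\]
Choose points $y_j$ such that the pairs $(y_j,f(y_j))$ are dense in
$\{(y,f(y)):f(y)>-\infty\}$. Since $\A_1$ is continuous, the supremum is the
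limit of $\max_{j\leq K}(\A_1(y_j)+f(y_j))$ as $K\to\infty$. Apply the first
statement and Lemma \ref{closed}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{poly}]
Realize the $H_i$ as in (\ref{GUE}). For Hermitian matrices $K_i$, the
Cauchy--Schwarz inequality for operators gives
\[
 \Bigl\|\sum_{i=1}^kA_i\otimes K_i\Bigr\|
 \leq\Bigl\|\sum_{i=1}^kA_i^2\Bigr\|^{1/2}\Bigl(\sum_{i=1}^k\|K_i\|^2\Bigr)^{1/2}.
\]
So each ordered eigenvalue is an invariant function of $G$, with Lipschitz
constant at most $(2/n)^{1/2}\|\sum_{i=1}^kA_i^2\|^{1/2}$ in the sense of
(\ref{lip}). This proves the first statement.

For the second, replace $\hat H_i$ by $\hat H_i/\max(1,\|\hat H_i\|/3)$. This
map commutes with conjugation and is $2$-Lipschitz for the operator norm. After
the replacement, each ordered eigenvalue of the polynomial is invariant with
Lipschitz constant $C_pn^{-1/2}$, so its variance is at most $C_pn^{-4/3}$. The
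replacement has no effect outside an event of probability at most $Cke^{-cn}$,
and all moments of $\|\hat H_i\|$ are bounded in $n$. It therefore changes the
eigenvalue by an amount that is exponentially small in $L^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{glass}]
Let $F$ be either of the two functionals. It is invariant under orthogonal maps
of the sphere and $1$-Lipschitz for the supremum norm. With independent standard
Gaussian matrices $G_{p,l,r}$ put
\[
 \mathcal H_K(v)=\sqrt{\frac nK}\,\sum_{p=1}^Pa_p\sum_{l=1}^K
 \prod_{r=1}^p\langle v,G_{p,l,r}v\rangle.
\]
This field has the same covariance as $\mathcal H$. Fix $n$ and let
$K\to\infty$. By the central limit theorem in a finite dimensional space of
polynomials, $F(\mathcal H_K)$ converges in law to $F(\mathcal H)$. The function
$\Phi=F(\mathcal H_K)$ is invariant and locally Lipschitz. Cauchy--Schwarz and
duality give, almost everywhere,
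\[
 \sum_{p,l,r}\|\nabla_{p,l,r}\Phi\|_1^2\leq n\,\sup_{|v|=1}\,
 \sum_{p=1}^P\frac{a_p^2}{K}\sum_{l=1}^K\sum_{r=1}^p\prod_{r'\neq r}
 \langle v,G_{p,l,r'}v\rangle^2.
\]
The expression under the supremum is a polynomial in $v$ whose coefficients are
empirical means. By the law of large numbers, the supremum converges in $L^1$ to
$\sum_ppa_p^2=\xi'(1)/2$. Since $\|\cdot\|_{3/2}\leq\|\cdot\|_1$, and since the
constant in (\ref{poincare}) does not depend on the number of matrices,
\[
 \Var F(\mathcal H)\leq\liminf_{K\to\infty}\Var F(\mathcal H_K)
 \leq C\xi'(1)\,n^{2/3}.\qedhere
\]
\end{proof}

\end{document}
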